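# Infinitely many solutions of the Brezis–Nirenberg problem on convex domains in dimensions 3, 4, 5 and 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^N$, $3\le N\le 6$, be a smooth bounded convex domain, and let $\lambda>0$ not be a Dirichlet eigenvalue. We prove that the Brezis–Nirenberg problem in $\Omega$ has infinitely many sign-changing solutions. No symmetry is assumed. The solutions are long chains of bubbles along a chord of $\Omega$.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain, $2^*=2N/(N-2)$, and $\lambda>0$. We study

$$-\Delta u=\lambda u+|u|^{2^*-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$

Brezis and Nirenberg [BN] found positive solutions for $N\ge4$ and $\lambda<\lambda_1$. They also showed that there are none when $N=3$, $\Omega$ is strictly star-shaped and $\lambda$ is small. Deng, He, Pan and Zhong [DHPZ] showed that an added logarithmic term can produce a positive solution in ranges where (1.1) has none. We address the underlying question for the unperturbed equation: for a fixed $\lambda$, does (1.1) have nontrivial solutions, and does it have infinitely many?

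The best previous results known to me are the following.

* **$N\ge7$.** There are infinitely many solutions for all $\Omega$ and $\lambda$ (Devillanova–Solimini [DS1]; see [SZ] for sign-changing ones).
* **$N=4,5,6$.** A nontrivial solution always exists; see [CFP], and [HLWW] for the last open case. Without symmetry, only finitely many were known for a given $\lambda$ [CFS, DS2, CW, CSZ]. Infinitely many were known in symmetric domains [FJ]. Constructions such as [LVWW, PRV] fix the number of bubbles and let $\lambda$ tend to a special value.
* **$N=3$.** In a general domain, solutions exist for $\lambda$ in left neighbourhoods of eigenvalues [BN, CFS, CP]. For general $\lambda$ even one nontrivial solution was not known. Sun, Wei and Yang [SWY1] obtained infinitely many solutions in the ball for all $\lambda>0$, solving Brezis' Open Problem 1.1 [B]; see also [SWY2] for small $\lambda$. They posed the same statement for strictly star-shaped domains as the *generalized Brezis open problem*.

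A *chord* is a pair of distinct points $P_0,P_1\in\partial\Omega$ whose open segment lies in $\Omega$. We say that $\Omega$ *has an extremal chord* if there is an open set $\mathcal U\subset\partial\Omega\times\partial\Omega$ with the following property: the set $\mathcal K$ of maximizers of $|P_0-P_1|$ in $\mathcal U$, or else the set $\mathcal K$ of minimizers, is nonempty, compact, and consists of chords. No nondegeneracy is required.

Every smooth bounded convex domain has an extremal chord: take the diameters. So does every smooth bounded domain with disconnected boundary: minimize over pairs on different components.

**Theorem.** *Let $3\le N\le6$, let $\Omega$ have an extremal chord, and let $\lambda>0$ not be a Dirichlet eigenvalue. For every sufficiently large integer $K$, problem (1.1) has a sign-changing solution with energy $KI_0+o(1)$, where $I_0>0$ depends only on $N$. In particular, (1.1) has infinitely many solutions.*

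For $N=3$ this solves the generalized Brezis problem for all smooth convex domains and all $\lambda$ outside the spectrum, including the whole interval $(0,\lambda_1)$. The theorem does not cover eigenvalues, or star-shaped domains without an extremal chord.

Besides standard tools, the proof uses two published facts. Call a finite-energy solution $Q$ of $-\Delta Q=|Q|^{2^*-2}Q$ in $\mathbb R^N$ *nondegenerate* if the kernel of its linearization in $D^{1,2}$ is the tangent space to its orbit under Möbius transformations.

1. The positive bubble is nondegenerate [BE].
2. In $\mathbb R^3$ there is a nondegenerate sign-changing solution. This is the theorem of Musso and Wei [MW] on the solutions of [dPMPP], also used in [SWY1]. We need it only for $N=3$, and we use no other property of that solution.

**Method.** We place $K$ bubbles with alternating signs along a chord. Reflection at its ends turns this chain into a periodic one, whose Hessian we control uniformly in $K$ by Fourier series. A topological argument then selects the chord.

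Using the number of bubbles as a parameter goes back to Wei and Yan [WY]. A fixed number of alternating bubbles on a symmetry axis appears in [BDP]. For $N=3$ we use the idea of [SWY1] of inverting a sign-changing solution at one of its zeros.

## 2. Chains of bubbles

Normalize the extremal chords to have length 1. We work in $\Omega_K=K\Omega$, with

$$\varepsilon=\lambda K^{-2},\qquad \mathcal L=-\Delta-\varepsilon,\qquad p=2^*-1\ge2,\qquad f(u)=|u|^{p-1}u.$$

We seek critical points of $I(u)=\frac12\langle\mathcal Lu,u\rangle-\frac1{2^*}\int|u|^{2^*}$ on $H^1_0(\Omega_K)$, normed by $\|\nabla u\|_2$. By scaling, $G=\mathcal L^{-1}:H^{-1}\to H_0^1$ is bounded independently of $K$.

We write $X\lesssim Y$ if $|X|\le CY$, and $X\preceq Y$ if $|X|\le C_\gamma K^\gamma Y$ for every $\gamma>0$. Let $\Gamma=c_N|x|^{2-N}$ be the fundamental solution of $-\Delta$. Put $s=N-2$ for $N\ge4$ and $s=3$ for $N=3$. Further, put

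$$\beta=4/s,\qquad \eta_k=\sum_{n\ge1}\frac{(-1)^{n+1}}{n^{k}},\qquad \eta=\eta_s,\qquad\sigma_i=(-1)^i,\qquad d_i=\min(i,K+1-i).$$

We use the following scales.

| | $\mu$ | $\theta=\sqrt{\mu/K}$ | $r$ | $r_\kappa$ |
|---|---|---|---|---|
| $N=3$ | $K^{-0.7}$ | $K^{-0.85}$ | $K^{-0.75}$ | $K^{-0.45}$ |
| $N\ge4$ | $K^{1/8}$ | $K^{-7/16}$ | $K^{-1/4}$ | not used |

The variables $b,q,\alpha,\kappa,\omega$ below occur only when $N=3$.

### 2.1. Profiles

For $N\ge4$, let $Q_m$ be the positive radial bubble with $Q_m\sim m|x|^{2-N}$ at infinity, and let $Q=Q_1$. Then $c_N\int f(Q_m)=m$. For $N=5,6$ we have $\|Q_m\|_2^2=A_0m^\beta$ for a constant $A_0$.

For $N=3$, fix a nondegenerate sign-changing $Q$. It corresponds to a real-analytic function on $S^3$, and we may assume its zero set in $\mathbb R^3$ is compact. Put $Q^\zeta(x)=|x|^{-1}Q(\zeta+x/|x|^2)$. Our profiles are

$$\widetilde Q(x)=t^{-1/2}Q^\zeta(O^{-1}x/t)=\frac{\tilde q}{|x|}+\frac{m\cdot x}{|x|^3}+O(|x|^{-3}),$$

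where $t>0$, $O\in SO(3)$, $\tilde q=t^{1/2}Q(\zeta)$ and $m=t^{3/2}O\nabla Q(\zeta)$. Together with translations, $(\zeta,O,t)$ are local coordinates on the Möbius group. We have $c_3\int f(\widetilde Q)=\tilde q$ and $c_3\int xf(\widetilde Q)=m$. Define

$$A=-\frac1{8\pi}\iint|x-x'|\,f(\widetilde Q(x))f(\widetilde Q(x')).$$

This is a bounded polynomial in $\widetilde Q$ for the norm $\sup(1+|x|)|\widetilde Q|$, so it is analytic in the parameters. Since $-|x|/8\pi$ is the fundamental solution of $\Delta^2$, we have $A=\|\widetilde Q\|_2^2$ when $\tilde q=0$.

The map $(\tilde q,m)$ is a submersion along $Z=\{\tilde q=0,\ m=e_1\}$. On the analytic manifold $Z$, the function $A=|\nabla Q(\zeta)|^{-4/3}\|Q^\zeta\|_2^2$ is positive and proper. Let $A_0$ be its minimum, and put

$$Z_K=\{\omega\in Z:A(\omega)\le A_0+K^{-1.8}\}.$$

Łojasiewicz's gradient inequality gives $|\nabla A|\gtrsim A-A_0$ near the minimum set. Hence $Z_K$ is a compact manifold, possibly without boundary, and

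$$|\nabla A|\gtrsim K^{-1.8}\quad\text{on }\partial Z_K. \tag{2.1}$$

Rotating and dilating the profiles in $Z$, we obtain coordinates $(\tilde q,m,\omega)$ in a fixed neighbourhood of the minimum set, with $A(0,m,\omega)=|m|^\beta A(\omega)$. We denote the corresponding profile by $Q_{\tilde q,m,\omega}$.

In all dimensions let $I_0=\frac1N\int|Q|^{2^*}$. For $N\ne4$ define $\delta$ by

$$\tfrac12c_NA_0\,\varepsilon\,\delta^{2-s}=2\eta/\beta. \tag{2.2}$$

Thus $\delta\asymp K^{-2}$ for $N=3,5$, and $\delta\asymp K^{-1}$ for $N=6$. For $N=4$, $\delta$ is an additional parameter with $\eta\le\varepsilon\log(1/\delta)\le8\eta$. Put $\Lambda=\delta^{s/2}$.

### 2.2. Chords

Fix a compact neighbourhood of $\mathcal K$ in $\mathcal U$. Let $V$ be the compact set of triples $v=(P_0,P_1,\text{frame})$ such that:

* $(P_0,P_1)/K$ lies in this neighbourhood;
* $L=|P_1-P_0|$ satisfies $|L-K|\le\mu$;
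* the frame is orthonormal, and in its coordinates $P_0=0$ and $P_1=Le_N$.

For large $K$ these pairs are chords of $\Omega_K$, and $|L-K|=\mu$ on $\partial V$. A nonnegative $C^2$ function $g$ satisfies $|\nabla g|^2\lesssim g$ locally. Applied to the length function, this shows that the chords make angles $O(\theta)$ with the normals at their ends.

### 2.3. Chains

All sequences are $2K$-periodic, with $|g|_2^2=\frac12\sum_{i\bmod 2K}|g_i|^2$ and $\Delta_ng_i=g_{i+n}-g_i$. "Even" and "odd" refer to the reflection $i\mapsto1-i$. We take:

* even real sequences $a,\alpha$, with $\alpha_1=0$, and with $\sum a_i=0$ if $N=4$;
* odd real sequences $b,q$;
* displacements $z_i=(z_i^\perp,z_i^N)\in\mathbb R^{N-1}\times\mathbb R$, with $z^\perp$ even, $z^\perp_1=0$, and $z^N$ odd.

Put $w=\Delta_1z$ and $\kappa=\Delta_1\alpha$. Let $\widehat Y$ be the space of all $y=(a,b,q,w)$, with norm

$$\|y\|^2=|a|_2^2+|b|_2^2+|w|_2^2+\sum_{k=1}^K\log(2K/k)\,\hat q_k^2.$$

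Here $\hat q_k$ are the coefficients of $q$ in the orthonormal basis proportional to $\sin(\pi k(i-\frac12)/K)$. Let $Y\subset\widehat Y$ be the subspace where $z_K^\perp=0$.

The parameters of a chain are $v\in V$, $y\in Y$ with $\|y\|\lesssim r$, $\kappa$ with $|\kappa|_2\le r_\kappa$, and $\omega_1,\dots,\omega_K\in Z_K$. Its centres and bubbles are

$$x_i=\tfrac LK\big((i-\tfrac12)e_N+z_i\big),\qquad Q_i(x)=\sigma_i\delta^{-\frac{N-2}2}\widetilde Q_i\Big(\frac{x-x_i}\delta\Big).$$

The profiles $\widetilde Q_i$, and the point sources $\ell_i$ that will approximate them, are as follows.

* For $N\ge4$, put $m_i=1+a_i$, $\widetilde Q_i=Q_{m_i}$, and $\ell_i(g)=\sigma_im_ig(x_i)$.
* For $N=3$, $\widetilde Q_i$ is $Q_{\sigma_i\delta q_i,\,(1+a_i)e_1+b_ie_3,\,\omega_i}$ rotated about $e_3$ through the angle $\alpha_i$. Its dipole moment $m_i$ is $(1+a_i)e_1+b_ie_3$ rotated in the same way. Put $\ell_i(g)=q_ig(x_i)+\sigma_im_i\cdot\nabla g(x_i)$.

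Every infinitesimal variation of the $K$ centres and profiles comes from a variation of the parameters. Indeed, moving $P_0,P_1$ supplies the transversal motions of $x_1,x_K$, and rotating the frame supplies $\alpha_1$. For $N=4$, varying $\delta$ supplies the mean of $a$.

Dots denote variations. By Cauchy–Schwarz, $|z_i|\lesssim r\sqrt{d_i}$, and $\|\dot y\|\le1$ implies

$$|\dot x_i|\lesssim\sqrt{d_i},\qquad|\dot x_i-\dot x_j|\lesssim\sqrt{|i-j|},\qquad\sum_i|\dot x_{i+n}-\dot x_i|\lesssim n\sqrt K. \tag{2.3}$$

Similarly, $|\dot\kappa|_2\le1$ implies $|\dot\alpha_i|\le\sqrt K$. We call $a_i,b_i,q_i,\alpha_i,\omega_i$ the *shape variables*. A function $\mathcal R$ of the parameters is *negligible* if, uniformly,

$$\mathcal R=o(\mu),\qquad\|\partial_y\mathcal R\|=o(r),\qquad|\partial_\kappa\mathcal R|_2=o(r_\kappa),\qquad|\partial_{\omega_i}\mathcal R|\preceq K^{-2}.$$

## 3. The periodic model

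In this section $L=K$, and $x_i,\ell_i$ are defined for all $i\in\mathbb Z$. Set

$$E(y,\kappa)=-\frac12\sum_{i=1}^K\sum_{j\in\mathbb Z\setminus\{i\}}\ell_i\otimes\ell_j\big(|x-x'|^{2-N}\big)-\frac{2\eta}\beta\sum_{i=1}^K|m_i|^\beta.$$

The first term equals $\frac12\sum_{i\bmod2K}\sum_{n\ge1}E_{i,n}$. With $j=i+n$, $\bar w=\Delta_nz_i/n$ and $X=e_N+\bar w$, the pair energy for $N\ge4$ is

$$E_{i,n}=(-1)^{n+1}n^{-s}m_im_j|X|^{-s}.$$

For $N=3$ it is

$$E_{i,n}=\frac{(-1)^{n+1}}{n^3}\Big(\frac{m_i\cdot m_j}{|X|^3}-\frac{3(m_i\cdot X)(m_j\cdot X)}{|X|^5}\Big)+\frac{(q_i\sigma_jm_j-q_j\sigma_im_i)\cdot X}{n^2|X|^3}-\frac{q_iq_j}{n|X|}.$$

The last series converges because $q$ has mean zero. Since $\sum_i\Delta_nz_i=0$, we have $\partial_yE(0,0)=0$. Let $H=\partial_y^2E(0,0)$, a quadratic form on $\widehat Y$.

**Lemma 1.** *The form $H$ is bounded uniformly in $K$. There are $c_0>0$, independent of $K$, and a subspace $Y^+\subset\{w^\perp=0\}$ such that $H\ge c_0\|\cdot\|^2$ on $Y^+$ and $H\le-c_0\|\cdot\|^2$ on its $H$-orthogonal complement in $\widehat Y$.*

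*Proof.* Expand even sequences in $\cos((i-\frac12)\vartheta)$ and odd ones in $\sin((i-\frac12)\vartheta)$, where $\vartheta\in\frac\pi K\mathbb Z\cap[0,\pi]$. In place of $q$ we expand the even sequence $\sigma q$. Different frequencies decouple. Write $c=\cos\vartheta$ and

$$\mathsf c_k=\sum_{n\ge1}\frac{(-1)^{n+1}\cos n\vartheta}{n^k},\qquad\mathsf s_k=\sum_{n\ge1}\frac{(-1)^{n+1}\sin n\vartheta}{n^k},\qquad\mathsf g_k=\eta_k-\mathsf c_k.$$

We have $n^{-k}=\int_0^1t^n\,d\nu_k$ for a positive measure $\nu_k$. Summing geometric series gives

$$\frac{\mathsf g_k}{1-c}=\int_0^1\frac{t(1-t)\,d\nu_k}{(1+t)(1+2tc+t^2)},\qquad\frac{\mathsf s_k}{\sin\vartheta}=\int_0^1\frac{t\,d\nu_k}{1+2tc+t^2}. \tag{3.1}$$

Both ratios are therefore positive and increasing in $\vartheta$. In the norm, $z$ has weight $2(1-c)$ and $\sigma q$ has weight $\log\frac{2\pi}{\pi-\vartheta}$. Expanding $E_{i,n}$ to second order gives three blocks.

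*(a) Transversal displacements.* For $z^\perp$ when $N\ge4$, and for $z^2$ when $N=3$, the symbol is $-2s\,\mathsf g_{s+2}$. By (3.1) it is comparable to $-(1-c)$.

*(b) The variables $(a,z^N)$.* The symbol is

$$\begin{pmatrix}2\mathsf c_s-2\eta(\beta-1)&2s\,\mathsf s_{s+1}\\2s\,\mathsf s_{s+1}&2s(s+1)\mathsf g_{s+2}\end{pmatrix}.$$

Its last entry is comparable to $1-c$. Put $\Theta=\mathsf s_{s+1}^2/\mathsf g_{s+2}$, which is continuous and positive on $[0,\pi)$. We have $\mathsf g_{s+2}'=\mathsf s_{s+1}\ge0$, and $\mathsf s_{s+1}'=\mathsf c_s$ is decreasing. Hence $\mathsf s_{s+1}^2=2\int_0^\vartheta\mathsf g_{s+2}'\mathsf c_s\ge2\mathsf g_{s+2}\mathsf c_s$, that is, $\Theta\ge2\mathsf c_s$. Since $\beta\ge1$, the Schur complement satisfies

$$2\mathsf c_s-2\eta(\beta-1)-\tfrac{2s}{s+1}\Theta\le\min\big(2\mathsf c_s,\,-\tfrac{s-1}{s+1}\Theta\big).$$

This is uniformly negative, because $\mathsf c_s(\pi)<0$. We put all $z^N$-modes in $Y^+$. At $\vartheta=0$ only $a$ is present, with coefficient $2\eta(2-\beta)$. For $N\ne4$ this is positive and we add that mode to $Y^+$. For $N=4$ the mode has been excluded.

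*(c) The variables $(\sigma q,b,z^1)$, for $N=3$.* Up to the signs of the basis vectors, the symbol is

$$M=\begin{pmatrix}\log(2+2c)&2\mathsf s_2&2\mathsf g_3\\2\mathsf s_2&4\mathsf g_3-6\eta&-6\mathsf s_4\\2\mathsf g_3&-6\mathsf s_4&-18\mathsf g_5\end{pmatrix}.$$

We claim that for $0<\vartheta<\pi$ it has signature $(+,-,-)$, with a positive vector in the span of the first two coordinates. We have $M_{33}<0$, and its Schur complement $M'$ has entries

$$M'_{11}=\log(2+2c)+\frac{2\mathsf g_3^2}{9\mathsf g_5},\qquad M'_{12}=2\mathsf s_2-\frac{2\mathsf g_3\mathsf s_4}{3\mathsf g_5},\qquad M'_{22}=4\mathsf g_3-6\eta+\frac{2\mathsf s_4^2}{\mathsf g_5}.$$

We use $6\eta=5.4092\ldots$, the monotonicity in (3.1), and the following values, truncated to four decimals.

| $\vartheta$ | $0$ | $\pi/2$ | $2\pi/3$ | $\pi$ |
|---|---|---|---|---|
| $\mathsf g_3/(1-c)$ | $\log2$ | 0.7888 | 0.8681 | 1.0517 |
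| $\mathsf g_5/(1-c)$ | 0.9015 | 0.9417 | | |
| $\mathsf s_2/\sin\vartheta$ | | 0.9159 | 1.1719 | |
| $\mathsf s_4/\sin\vartheta$ | | 0.9889 | 1.0575 | 1.2020 |

They show that $M'$ always has a negative vector.

* If $c\ge0$, then $M'_{22}\le3.16(1-c)-5.40+2.18(1+c)<0$.
* If $-\frac12\le c\le0$, then $M'_{11}<0.97$, $M'_{22}<0.99$ and $M'_{12}>1.02$. So $(1,-1)$ is negative.
* If $c\le-\frac12$, then
$$M'_{11}\le\log(2+2c)+0.262(1-c),\qquad M'_{12}\ge1.44\sin\vartheta,\qquad M'_{22}\le1.87-1.14c.$$
For $c\le-\frac34$ this gives $M'_{11}<0$. For $-\frac34\le c\le-\frac12$, use $\log(2+2c)\le1+2c$ and $\sin\vartheta-c\ge1.36$. The value of $M'$ on $(2,-1)$ is then at most $6.92-5.76(\sin\vartheta-c)<0$.

Next we find the positive vector. If $c>-\frac12$, then $M_{11}>0$. If $c\le-\frac34$, then $M_{22}>0.6$. In between, $M_{11}+2M_{12}+M_{22}>-0.7+3-0.21>0$. This proves the claim.

After normalization by the weights, $M$ extends continuously to $[0,\pi]$. Its limit at $0$ is

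$$(\log4)\oplus\begin{pmatrix}-6\eta&-6\eta\\-6\eta&-9\eta\end{pmatrix},$$

and its limit at $\pi$ is $\operatorname{diag}(-2,\frac52\zeta(3),-\frac92\mathsf g_5(\pi))$. The claim holds for these limits too, so by compactness it holds uniformly. For each frequency we add a uniformly positive unit vector $(\sigma q,b,0)$ to $Y^+$. At $\vartheta=0$ only $\sigma q$ is present, and at $\vartheta=\pi$ only $b$. Both modes are positive, and we add them as well. ∎

Let $\Pi$ be the $H$-orthogonal projection onto $Y^+$; it is uniformly bounded. Let $Y^-$ be the orthogonal complement of $Y^+$ in $Y$ for the norm. Let $\mathcal O_\kappa$ be the isometry of $\widehat Y$ that rotates each $w_i^\perp$ through $-(\alpha_i+\alpha_{i+1})/2$; for $N\ge4$ it is the identity. We use coordinates $y^\pm\in Y^\pm$ on $Y$, defined by

$$y=y^++y^--\Pi\mathcal O_\kappa y^-. \tag{3.2}$$

In these coordinates $\|\partial_\kappa y\|\lesssim\sqrt K\|y^-\|$.

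**Lemma 2.** *For $\|y^\pm\|\le r$ and $|\kappa|_2\le r_\kappa$ we have $E-E(0,0)=o(\mu)$ and $\|\partial_yE\|\lesssim r$. Moreover, in the coordinates $(y^+,y^-,\kappa)$ and for some $c_1>0$,*

$$\begin{aligned}\partial_{y^+}E\cdot y^+&\ge c_1r^2&&\text{if }\|y^+\|=r,\\ \partial_{y^-}E\cdot y^-&\le-c_1r^2&&\text{if }\|y^-\|=r,\\ \partial_\kappa E\cdot\kappa&\le-c_1r_\kappa^2&&\text{if }|\kappa|_2=r_\kappa.\end{aligned} \tag{3.3}$$

*Proof.* We have $|\bar w|_2\le|w|_2$ and $|\bar w|_\infty\lesssim n^{-1/2}|w|_2$. It follows that $\partial_y^3E$ is uniformly bounded. This is immediate for the terms with a factor $n^{-k}$, $k\ge2$. Every third derivative of $q_iq_j/(n|X|)$ contains a variation of $\bar w$, which supplies an extra factor $n^{-1/2}$.

The pair energy is invariant under rotations about the axis, and $|\alpha_l-\alpha_i|\lesssim\sqrt n|\kappa|_2$ for $i\le l\le i+n$. The $q_iq_j$ term does not involve $\alpha$. Hence

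$$\partial_y^2E(0,\kappa)=H\circ\mathcal O_\kappa+O(r_\kappa).$$

For $N=3$ the linear term is

$$\partial_yE(0,\kappa)\,y=\tfrac12\sum_{i,n}(-1)^{n+1}n^{-3}(\cos\Delta_n\alpha_i-1)(a_i+a_{i+n}-3\bar w\cdot e_3).$$

Since $|\Delta_n\alpha|_2\le\min(n,K)|\kappa|_2$, this functional has norm $\preceq r_\kappa^2$, which is $o(r)$. Its $\kappa$-derivative is $\preceq r_\kappa$. Likewise $E(0,\kappa)-E(0,0)\preceq r_\kappa^2$. This proves the first two assertions.

By (3.2), $H[\mathcal O_\kappa y]=H[y^+]+H[(1-\Pi)\mathcal O_\kappa y^-]$. Also $\|(1-\Pi)\mathcal O_\kappa y^-\|\ge\|y^-\|$, because $\mathcal O_\kappa y^-\perp Y^+$. Lemma 1 now gives the first two inequalities of (3.3).

The terms at least quadratic in $y$, and the change of variables (3.2), contribute $O(\sqrt Kr^2)=o(r_\kappa)$ to $\partial_\kappa E$. The linear term also contributes $o(r_\kappa)$. It remains to consider

$$\partial_\kappa E(0,\kappa)\cdot\kappa=-\sum_n(-1)^{n+1}n^{-3}g_n,\qquad g_n=\tfrac12\sum_i\psi(\Delta_n\alpha_i),\qquad\psi(t)=t\sin t.$$

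Both for this $\psi$ and for $\psi(t)=t^2$, we have $g_n\lesssim n^2|\kappa|_2^2$ and $g_{n+1}-g_n\lesssim n|\kappa|_2^2$. Summation by parts bounds the tail $n>n_0$ by $C|\kappa|_2^2/n_0$. Since $|\kappa|_2\to0$, we may therefore replace $t\sin t$ by $t^2$, with error $o(|\kappa|_2^2)$. The resulting form in $\alpha$ has symbol $-2\mathsf g_3\le-2(1-c)\log2$. So it is at most $-(\log2)|\kappa|_2^2$. ∎

## 4. The Green function

Let $\Gamma_\varepsilon$ be the radial fundamental solution of $\mathcal L$ given by the Bessel function of the second kind. For $N=3$ it is $\cos(\sqrt\varepsilon|x|)/(4\pi|x|)$. Put $D=\Gamma_\varepsilon-\Gamma$. For $|x|\lesssim K$,

$$|\partial^kD|\lesssim\varepsilon|x|^{4-N-k}, \tag{4.1}$$

with an extra factor $1+|\log(|x|/K)|$ when $N=4$ and $k=0$.

We also write $G$ for the kernel of $G$. Let $G^0$ and $G_{\rm sl}$ be the Dirichlet Green functions of $-\Delta$ in $\Omega_K$ and in the slab $\{0<x\cdot e_N<L\}$. We use the standard bounds $G,G^0\lesssim|x-x'|^{2-N}$ and $|\nabla G^0|\lesssim|x-x'|^{1-N}$.

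Put $d(x)=\min_l|x-P_l|$ and $B_i=B(x_i,\frac14)$. Fix a small $c_2>0$. Let $\mathcal T$ be the set of $x\in\Omega_K$ with $\operatorname{dist}(x,\partial\Omega_K)\ge c_2d(x)$ and with inward height at least $c_2|x-P_l|$ above the tangent plane at $P_l$, for $l=0,1$. Since $\mathcal K$ is compact and consists of chords orthogonal to the boundary, $\mathcal T$ contains the balls $B_i$ and the segments joining consecutive centres. Moreover $d\asymp d_i$ on $B_i$.

**Lemma 3.** *On $\mathcal T\times\mathcal T$ we have $G=G_{\rm sl}+D(x-x')+T+R$, with $T,R$ symmetric. Writing $\bar d=d(x)+d(x')$, and $\partial'$ for derivatives in $x'$,*

$$|\partial^k\partial'^lT|\lesssim\theta\bar d^{\,2-N-k-l},\qquad|\partial^kR|\lesssim K^{-1}\bar d^{\,3-N}d(x)^{-k},$$

$$|\partial^k\partial'^lR|\lesssim K^{-1}\bar d^{\,2-N}d(x)^{-k}d(x')^{1-l}\qquad(l\ge1).$$

*If $x,x'$ lie on the axis, then $|\partial_\perp\partial'_\perp T|\lesssim\theta^2\bar d^{-N}$.*

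*Proof.* Let $x'_l$ be the mirror image of $x'$ in the tangent plane at $P_l$. Let $\tilde x'_l$ be its mirror image in the wall of the slab through $P_l$. Define

$$T=\sum_{l=0,1}\big(\Gamma(x-\tilde x'_l)-\Gamma(x-x'_l)\big).$$

The two planes make an angle $O(\theta)$, which gives the first bound. On the axis, $\partial_\perp\partial'_\perp\Gamma(x-x_l')$ is an even function of the transversal part of the normal. This gives the last bound.

The bounds on $R$ are scale invariant, so we prove them in $\Omega$, without the factor $K^{-1}$. Write $R=R_1+R_2$, where $R_1=G^0-G_{\rm sl}-T$ and $R_2=G-G^0-D$. Both are annihilated by $\Delta(\Delta+\lambda)$ in each variable. By interior estimates, applied with a smaller $c_2$, it suffices to prove $R_j\lesssim\bar d^{\,3-N}$ and $|\partial'R_j|\lesssim\bar d^{\,2-N}$.

By the method of images, $R_1$ equals $G^0-\Gamma(x-x')+\sum_l\Gamma(x-x'_l)$ up to a function bounded in $C^1$. This is bounded in $C^1$ unless $x,x'$ are both near the same endpoint, say $P_0=0$. In that case let $h$ be the height above the tangent plane. The function $G^0$ lies between the Green functions of an interior tangent ball and of the complement of an exterior tangent ball, of a fixed radius $\rho$. These are

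$$\Gamma(x-x')-c_N\big(|x-x'|^2+4h_\mp(x)h_\mp(x')\big)^{\frac{2-N}2},\qquad h_\mp(x)=h(x)\mp\frac{|x|^2}{2\rho}.$$

Since $|x-x'_0|^2=|x-x'|^2+4h(x)h(x')$, we obtain

$$G^0-\Gamma(x-x')+\Gamma(x-x_0')\lesssim d(x)d(x')\bar d^{\,1-N}.$$

The left side is harmonic, so both bounds for $R_1$ follow.

The resolvent identity $G-G^0=\lambda GG^0$ and (4.1) give $R_2\lesssim|x-x'|^{3-N}$ and $|\partial'R_2|\lesssim|x-x'|^{2-N}$. Apply the interior $L^1$–$L^\infty$ estimate in a ball about $x'$ of radius comparable to $d(x')$. It replaces $|x-x'|$ in these bounds by $|x-x'|+d(x')\gtrsim\bar d$. ∎

We record two consequences. On $B_i\times B_j$ with $i\ne j$, all derivatives of $G$ are $\lesssim|i-j|^{-1}$. On every $B_i\times B_j$, all derivatives of $G-\Gamma_\varepsilon$ are $\lesssim(d_i+d_j)^{-1}$, and they gain a factor $d_i^{-1}$ if at least one derivative falls on $x$.

## 5. The energy of a chain

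Let $\chi_i=\chi(\cdot-x_i)$, where $\chi$ is a radial cutoff equal to 1 on $B(0,\frac18)$ and supported in $B(0,\frac14)$. Define

$$S_i=\chi_if(Q_i),\qquad S=\sum_{i=1}^KS_i,\qquad W=GS,$$

$$J=\frac p{p+1}\sum_i\int\chi_i|Q_i|^{p+1}-\frac12\int SW,\qquad\mathcal J=c_N\Lambda^{-2}(J-KI_0).$$

For $N=3$ put $\mathcal A=\frac{2\eta}\beta\sum_i\big(A(\omega_i)/A_0-1\big)|m_i|^\beta$. Otherwise put $\mathcal A=0$. Then

$$\mathcal A\lesssim K^{-0.8},\qquad\|\partial_y\mathcal A\|\lesssim K^{-1.3},\qquad\partial_\kappa\mathcal A=0. \tag{5.1}$$

**Proposition 4.** *There is a function $\Phi=E+s\eta(K-L)-\mathcal A+\text{(negligible)}$ such that $\mathcal J=\Phi$ for $N\ne4$. For $N=4$, $\Phi$ is independent of $\delta$ and*

$$\mathcal J=\Phi+\Big(\eta-\frac\varepsilon4\log\frac K\delta\Big)\sum_im_i^2+O(K^C\delta), \tag{5.2}$$

*with the error measured in $C^1$ with respect to $(y,\log\delta)$.*

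*Proof.* **Step 1: self-energies.** Consider

$$J_i=\frac p{p+1}\int\chi_i|Q_i|^{p+1}-\frac12\iint\Gamma_\varepsilon(x-x')S_i(x)S_i(x').$$

It does not depend on $x_i$ or $\alpha_i$. All errors in this step are in $C^1$ of the shape variables. With $\Gamma$ in place of $\Gamma_\varepsilon$, the expression equals $I_0+O(\Lambda^{p+1})$, and $\Lambda^{p-1}\lesssim K^{-2}$.

For $N\ne4$, the leading term of $D$ is $\varepsilon$ times the fundamental solution of $\Delta^2$. The remainder is $O(\varepsilon^2|x|^{6-N})$, with a logarithm if $N=6$. For $N=3$ we also have $\int|S_i||x-x_i|^k\lesssim\delta^{k+1/2}$ for $k\le3$, and $A(\pm\delta q,m,\omega)=|m|^\beta A(\omega)+O(\delta)$. By (2.2),

$$c_N\Lambda^{-2}(J_i-I_0)=-\frac{2\eta}\beta\frac{A(\omega_i)}{A_0}|m_i|^\beta+O(K^{-2}),$$

where $A\equiv A_0$ for $N=5,6$. The sum of the errors is negligible.

For $N=4$ we have $D=\frac\varepsilon{8\pi^2}(\log(K/|x|)+C)+O(|x|)$ near 0. Hence

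$$c_4\Lambda^{-2}(J_i-I_0)=-\frac\varepsilon4m_i^2\Big(\log\frac K{\delta m_i}+C'\Big)+O(\delta),$$

and $\varepsilon\sum m_i^2(\log m_i-C')$ is negligible.

**Step 2: point sources.** By Taylor's formula, and radial symmetry when $N\ge4$,

$$c_N\Lambda^{-1}\int S_ig-\ell_i(g)\preceq K^{-2}\|g\|_{C^2(B_i)}. \tag{5.3}$$

The same holds for derivatives in the shape variables. For $N=4$, the factor $K^{-2}$ can be replaced by $\delta$.

The rest of $\int SW$ consists of pairings of $S_i\otimes S_j$ with $\Gamma_\varepsilon$ for $i\neq j$, and with $G-\Gamma_\varepsilon$ for all $i,j$. Replace $c_N\Lambda^{-1}S_i$ by $\ell_i$ in these pairings. The error in $\mathcal J$ is $\preceq K^{-1}$, and its derivative in each shape variable is $\preceq K^{-2}$. By (2.3) and the translation invariance of $\Gamma_\varepsilon$, its derivative along $\dot x$ is

$$\preceq K^{-2}\Big(\sum_{i\ne j}|i-j|^{-3/2}+\sum_{i,j}(d_i+d_j)^{-1}d_i^{-1/2}\Big)\preceq K^{-1}.$$

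So the error is negligible. For $N=4$ it is $O(K^C\delta)$ in $C^1$. This includes the derivative in $\log\delta$, because $Q_i$ depends on $\delta$ and $m_i$ only through $\delta m_i$.

**Step 3: the slab.** By the method of images, $G_{\rm sl}$ contributes exactly the first term of $E$, with all positions multiplied by $L/K$. Its $mm$ part is $K\eta+o(K)$, has $y$-gradient $O(\sqrt K)$ and $\kappa$-gradient $O(1)$, and is multiplied by $(K/L)^s$. Its $qm$ and $qq$ parts are bounded in $C^1$ and are multiplied by $1+O(\mu/K)$. The dilation therefore adds $s\eta(K-L)$ and a negligible term.

It remains to show that $\sum_{i,j}\ell_i\otimes\ell_j(T+R')$ is negligible, where $R'=R+\mathbf 1_{i\ne j}D$.

**Step 4: the remainder for $N\ge4$.** By Lemma 3 and (4.1), the $i$-th absolute row sum is $\preceq\theta/d_i+1/K$. So the total is $\preceq1$, and its $a$-gradient is $\preceq\theta+K^{-1/2}$. By (2.3), its derivative along $\dot x$ is

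$$\preceq\sum_i\Big(\frac\theta{d_i}+\frac1K\Big)d_i^{-1/2}+\frac1K\sum_{n\le K}n^{-2}\,n\sqrt K\preceq\theta+K^{-1/2}.$$

These bounds make it negligible.

**Step 5: the remainder for $N=3$.** With $n=1+|i-j|$, we have at $(x_i,x_j)$

$$R'\lesssim\frac1K,\qquad|\partial'R'|\lesssim\frac1{K(d_i+d_j)},\qquad|\partial\partial'R'|+|\partial'^2R'|\lesssim\frac1{Kd_id_j}+\frac1{K^2n}.$$

These bounds, and the general bounds on $T$, persist after differentiation along $\dot x$, since $|\dot x_i|\lesssim d_i$ and $|\dot x_i-\dot x_j|\lesssim n$. No term depends on $\omega$.

*The $mm$ terms.* Their absolute sum is $\preceq K^{-1}$ for $R'$ and $\lesssim\theta$ for $T$. This controls the value and the $y$-derivative. It also bounds the $\kappa$-derivative of the $R'$ part by $\preceq K^{-1/2}$, which is $o(r_\kappa)$.

A variation of $\kappa$ moves $m_i$ transversally. By the last assertion of Lemma 3, together with $|z_i|\lesssim r\sqrt{d_i}$ and $|b_j|\lesssim r$,

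$$|\partial_\perp(m_j\cdot\partial')T(x_i,x_j)|\lesssim\theta(\theta+r)(d_i+d_j)^{-3}.$$

So the $T$ part has $\kappa$-derivative $O(\sqrt K\theta r)=o(r_\kappa)$.

*The $qm$ terms.* Their absolute sum is $\preceq\sum_i|q_i|(K^{-1}+\theta/d_i)\lesssim K^{-5/4}$. This controls everything except the $q$-gradient, whose $i$-th entry is $2\sum_j\sigma_jm_j\cdot\partial'(T+R')(x_i,x_j)$. The $T$ part is $\lesssim\theta/d_i$. In the $R'$ part we sum by parts, using the alternating signs, and obtain

$$\preceq\frac1{Kd_i}+\frac1K\sum_j\frac{|m_{j+1}-m_j|}{d_i+d_j}\lesssim\frac1{K\sqrt{d_i}}.$$

Hence the $q$-gradient has norm $\preceq\theta$, which is $o(r)$.

*The $qq$ terms.* By Hilbert's inequality, the matrix $T(x_i,x_j)$ has $\ell^2$ operator norm $O(\theta)$. The absolute sum of the $qq$ terms is $O(r^2)$. Only the $q$-gradient of the $R'$ part remains.

The $i$-th row of $R'$ has supremum and total variation $\lesssim K^{-1}\log(2K/d_i)$. Also $\sum_i\log^2(2K/d_i)\lesssim K$. Summation by parts therefore shows that $R'$ maps the $k$-th normalized sine to a vector of norm $O(1/k)$. By the definition of $\|y\|$,

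$$|R'q|_2\lesssim\sum_k\frac{|\hat q_k|}k\le\|y\|\Big(\sum_{k\le K}\frac1{k^2\log(2K/k)}\Big)^{1/2}=o(r).\qquad∎$$

## 6. Reduction to finite dimensions

**Proposition 5.** *For large $K$ there is $\phi\in H_0^1(\Omega_K)$, of class $C^1$ in the parameters and with $\|\phi\|=o(1)$, such that $F=I(W+\phi)$ has the following properties.*

1. *At a critical point of $F$, the function $W+\phi$ is a critical point of $I$.*
2. *$\Lambda^{-2}(F-J)$ is negligible. For $N=4$ it is $O(K^C\delta)$ in $C^1$ with respect to $(y,\log\delta)$.*

*Proof.* In Steps 1–3, dots denote a variation in which every centre and every shape variable has speed at most 1.

**Step 1: the approximate solution.** On $B_i$ put

$$\varrho=\delta+|x-x_i|,\qquad U=\Lambda\varrho^{-\max(N-2,2)},\qquad h_i=W-Q_i.$$

Then $Q_i$ and its shape derivatives are $O(U)$, and $|\nabla Q_i|\lesssim U/\varrho$. Also $U\gtrsim\Lambda$, $U^{p-1}\lesssim\delta^2\varrho^{-4}$, and $\|U\|_{L^{2^*}(B_i)}\lesssim1$. We have

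$$h_i=(\Gamma*S_i-Q_i)+D*S_i+(G-\Gamma_\varepsilon)S_i+\sum_{j\ne i}GS_j.$$

The first term is $O(\Lambda^p)$. The last two are $\preceq\Lambda$, by (5.3) and the bounds at the end of Section 4. The same holds for their gradients and variations. For the second term we use (4.1) and the choice of $\delta$. When $N=3$ this amounts to $\varepsilon\|S_i\|_1\lesssim\Lambda$. When $N=5,6$ it amounts to $\varepsilon\varrho^{4-N}\lesssim1$, and when $N=4$ to $\varepsilon\log(K/\delta)\lesssim1$. Thus

$$|h_i|+\varrho|\dot h_i|\preceq\Lambda\quad(N\ge4),\qquad|h_i|+|\nabla h_i|+|\dot h_i|\preceq\Lambda\quad(N=3). \tag{6.1}$$

Differentiating the definition of $J$ gives

$$\dot J=-\sum_i\int\dot S_ih_i+O\Big(\Lambda^{p+1}\sum_i|\dot x_i|\Big). \tag{6.2}$$

For $N=3$ we need more. Put $\tau_i=|h_i(x_i)|/\Lambda$ and apply (6.2) to a variation of $q_i$. We have $c_3\int\partial_{q_i}S_i=\Lambda(1+o(1))$ and $\int|\partial_{q_i}S_i|\varrho\lesssim\Lambda\delta$. Hence $\tau_i\preceq|\partial_{q_i}\mathcal J|+\delta$. Proposition 4 and Lemma 2 then give

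$$h_i\preceq\Lambda(\tau_i+\varrho),\qquad|\tau|_2\preceq r\qquad(N=3). \tag{6.3}$$

On $\Omega'=\Omega_K\setminus\bigcup B(x_i,\frac18)$, formula (5.3) and interior estimates for $G$ give $|W|+|\dot W|\lesssim\Lambda\sum_jg_j^{2-N}$, where $g_j=1+|x-x_j|$. Hölder's inequality gives

$$\Big(\sum g_j^{2-N}\Big)^{2^*}\le\Big(\sum g_j^{-1}\Big)^p\sum g_j^{p-2N}.$$

Therefore

$$\int_{\Omega'}|W|^{2^*}+|\dot W|^{2^*}\preceq K\Lambda^{2^*}\quad(N\ge4),\qquad\preceq K^3\Lambda^6\quad(N=3). \tag{6.4}$$

By Schur's test, the kernel $\Gamma$ has norm $O(\log K)$ on $L^2(\bigcup B_i)$. With Sobolev's inequality in each ball, this yields

$$\sum_i\|\phi\|^2_{L^{2^*}(B_i)}\preceq\|\phi\|^2\qquad\text{for }\phi\in H^1_0(\Omega_K). \tag{6.5}$$

Now $I'(W)=S-f(W)$, and $\chi_i(f(W)-f(Q_i))\preceq U^{p-1}|h_i|$. Using (6.1), (6.3), (6.4) and the dual of (6.5), we get

$$\|I'(W)\|_{H^{-1}}\preceq\mathfrak e,\qquad\mathfrak e:=K\Lambda^2\quad(N\ge4),\qquad\mathfrak e:=\delta^{1/2}\Lambda r\quad(N=3).$$

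In all cases $\mathfrak e\lesssim K^{-3}$.

**Step 2: the correction.** Put $V_i=\chi_if'(Q_i)$ and $\mathcal Z_i=V_i\cdot\ker(-\Delta-f'(Q_i))$. Give $\mathcal Z_i$ the $L^{(2^*)'}$ norm, written $|\cdot|$. Suppose

$$\mathcal L\phi-\sum V_i\phi=g+\sum\xi_i,\qquad\xi_i\in\mathcal Z_i,\qquad\phi\perp_{L^2}\mathcal Z_i\ \text{ for all }i.$$

We claim that

$$\|\phi\|+\Big(\sum|\xi_i|^2\Big)^{1/2}\preceq\|g\|_{H^{-1}}. \tag{6.6}$$

Let $k_i=V_i\phi+\xi_i$ and $n_i=\|\phi\|_{L^{2^*}(B_i)}+|\xi_i|$. Then $\|k_i\|_{(2^*)'}\lesssim n_i$ and $\|k_i\|_1\preceq\delta^{(N-2)/2}n_i\lesssim n_i/K$. On $B_i$ write $\phi=\phi_i+\phi_i'$, where $\phi_i=\Gamma*k_i$ and

$$\phi_i'=Gg+D*k_i+(G-\Gamma_\varepsilon)k_i+\sum_{j\ne i}Gk_j.$$

By (6.5), the kernel bounds and Schur's test,

$$\Big(\sum\|\phi_i'\|^2_{L^{2^*}(B_i)}\Big)^{1/2}\preceq\|g\|_{H^{-1}}+K^{-1}|n|_2.$$

In $\mathbb R^N$ we have $-\Delta\phi_i-V_i\phi_i-\xi_i=V_i\phi_i'$, and $\int\phi_i\xi=-\int\phi_i'\xi$ for all $\xi\in\mathcal Z_i$. This system for $(\phi_i,\xi_i)$ is uniformly invertible. Indeed, without the cutoff this is the Fredholm alternative. The profiles range over a compact part of one orbit, and the cutoff is a small perturbation after rescaling.

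Hence $n_i\lesssim\|\phi_i'\|_{L^{2^*}(B_i)}$, and absorbing the last term gives $|n|_2\preceq\|g\|_{H^{-1}}$. Since $\phi=G(g+\sum k_i)$, (6.6) follows. The linear problem has index zero, so it is uniquely solvable.

By (6.1) and (6.4), $\|f'(W)-\sum V_i\|_{N/2}\preceq K^{-1}$. So on the ball $\|\phi\|\le K^{-2}$, the map $\phi\mapsto f(W+\phi)-f(W)-\sum V_i\phi$ has Lipschitz constant $\preceq K^{-1}$ into $H^{-1}$. The contraction principle and the implicit function theorem give a $C^1$ family $\phi$, orthogonal to all $\mathcal Z_i$, with

$$I'(W+\phi)=\xi=\sum\xi_i,\qquad\|\phi\|+\Big(\sum|\xi_i|^2\Big)^{1/2}\preceq\mathfrak e.$$

**Step 3: comparison of $F$ and $J$.** We have $F-I(W)\preceq\mathfrak e^2$. With $\chi_0=1-\sum\chi_i$,

$$I(W)-J=-\sum_i\int\chi_i\Big(\frac{|W|^{p+1}-|Q_i|^{p+1}}{p+1}-f(Q_i)h_i\Big)-\int\chi_0\frac{|W|^{p+1}}{p+1}.$$

The first integrand is $\preceq U^{p-1}\Lambda^2$. With (6.4), we get $F-J\preceq K^{-1}\Lambda^2$.

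Next,

$$\dot F=\int(S-f(W+\phi))\dot W+\int\phi\dot S+\langle\xi,\dot\phi\rangle.$$

Put $\psi_i=h_i+\phi$ and subtract (6.2). This gives

$$\begin{aligned}\dot F-\dot J={}&-\sum_i\int\chi_i\big(f(Q_i+\psi_i)-f(Q_i)-f'(Q_i)\psi_i\big)\dot Q_i\\&-\sum_i\int\chi_i\big(f(Q_i+\psi_i)-f(Q_i)\big)\dot h_i+\langle\xi,\dot\phi\rangle+\mathcal R_0.\end{aligned}$$

Here $\mathcal R_0$ collects the terms containing $\chi_0$ or $\dot\chi_i$, and it obeys the bound in (6.4). Differentiating the orthogonality conditions gives $\langle\xi,\dot\phi\rangle\preceq\mathfrak e^2/\delta$, or $\preceq\mathfrak e^2$ if the centres are fixed. Since $p\ge2$, the first bracket is $O(U^{p-2}\psi_i^2+|\psi_i|^p)$.

For $N\ge4$, by (6.1) and (6.5), the two sums are

$$\preceq\sum_i\int_{B_i}\frac{U^{p-1}(\Lambda^2+\phi^2)+U|\phi|^p}\varrho\preceq K\Lambda^2\delta^2\int_{B_1}\varrho^{-5}+\frac{\mathfrak e^2}\delta\preceq K^{-1}\Lambda^2.$$

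For $N=4$, all the bounds in this step are in fact $O(K^C\delta\Lambda^2)$.

For $N=3$, (6.3) gives $\sum_i\int U^4h_i^2\preceq\mathfrak e^2$. The first sum is therefore $\preceq\mathfrak e^2/\delta=K^{-3/2}\Lambda^2$, and it is $\preceq\mathfrak e^2$ if the centres are fixed. The second sum is

$$\preceq\Lambda\sum_i\int_{B_i}\big(U^4|\psi_i|+|\phi|^5\big)\preceq\delta\sqrt K\,r\Lambda^2\lesssim K^{-9/4}\Lambda^2.$$

Unit variations of $y$ or $\kappa$ have speeds $O(\sqrt K)$. For $N\ge4$, the $y$-gradient of $\Lambda^{-2}(F-J)$ is thus $\preceq K^{-1/2}$. For $N=3$, its gradients in $y$, $\kappa$ and $\omega_i$ are $\preceq K^{-1}$, $K^{-7/4}$ and $K^{-9/4}$ respectively. This proves assertion 2.

**Step 4: the multipliers vanish.** At a critical point of $F$, choose $i$ with $|\xi_i|$ largest. Write $\xi_i=V_i\Psi$, with $\Psi$ in the kernel. By nondegeneracy and Section 2.3, there is a variation that moves only the $i$-th bubble and has $\dot Q_i=\Psi$. It moves $x_i/\delta$ and the profile with speed $O(|\xi_i|)$.

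Then $\dot S_i=\xi_i+\dot\chi_if(Q_i)$ and $\langle\xi,\dot\phi\rangle=O(|\xi_i|^2\|\phi\|)$. Using $\|\xi_j\|_1\preceq|\xi_j|/K$ and the kernel bounds, we find

$$0=\dot F=\langle\xi,G\dot S_i\rangle+\langle\xi,\dot\phi\rangle=\int\xi_i\,(\Gamma*\xi_i)+o(|\xi_i|^2).$$

The integral is $\gtrsim|\xi_i|^2$, so $\xi=0$. ∎

## 7. Proof of the theorem

We use a version of Ważewski's retract principle.

**Lemma 6.** *Let $V$ be a compact subset of a manifold, with an interior point $v_0$. Let $X^+$ and $X^-$ be finite products of compact manifolds with possibly empty boundary, each product having a ball of positive dimension as a factor. Let $\mathcal F$ be $C^1$ near $V\times X^+\times X^-$. Assume:*

1. *the outward normal derivative of $\mathcal F$ is positive on the boundary of each factor of $X^+$, and negative on the boundary of each factor of $X^-$;*
2. *$\max_{\{v_0\}\times X^+\times X^-}\mathcal F<\inf_{\partial V\times X^+\times X^-}\mathcal F$.*

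*Then $\mathcal F$ has a critical point in $V\times X^+\times X^-$.*

*Proof.* Suppose not. Near each point there is a vector field that strictly decreases $\mathcal F$, points strictly inward on the faces of $X^+$, and points strictly outward on the faces of $X^-$. At a point lying on some faces, take the sum of the corresponding signed normals. These conditions are convex, so a partition of unity gives a smooth global field with the same properties.

Fix $x^+\in X^+$ and start the flow on $\{(v_0,x^+)\}\times X^-$. By assumption 2, no trajectory reaches $\partial V$. Since $\mathcal F$ decreases at a uniform rate, every trajectory exits in finite time, necessarily through $\partial X^-$. The exit is transversal, so the exit time is continuous.

The $X^-$-component of the exit point is then a retraction of $X^-$ onto $\partial X^-$. This is impossible, because the mod 2 fundamental class of $\partial X^-$ is nonzero but bounds in $X^-$. ∎

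Suppose first that $\mathcal K$ consists of maximizers. Then $L\le K$ on $V$, and $L=K-\mu$ on $\partial V$. Choose $v_0$ with $L=K$. In the coordinates (3.2), put

$$X^+=\{\|y^+\|\le r\},\qquad X^-=\{\|y^-\|\le r\}\times\{|\kappa|_2\le r_\kappa\}\times(Z_K)^K.$$

The last two factors of $X^-$ are omitted for $N\ge4$.

**The case $N\ne4$.** Let $\mathcal F=c_N\Lambda^{-2}(F-KI_0)$. By Propositions 4 and 5,

$$\mathcal F=E+s\eta(K-L)-\mathcal A+\text{(negligible)}.$$

Lemma 2 and (5.1) give assumption 1 on the $y^\pm$ and $\kappa$ faces. Here we use that (3.2) changes $\kappa$-derivatives only by $O(\sqrt Kr^2)=o(r_\kappa)$. Where $\omega_i\in\partial Z_K$, the outward derivative of $\mathcal A$ is $\gtrsim K^{-1.8}$ by (2.1). That of the remaining terms is $\preceq K^{-2}$. So assumption 1 holds on these faces too.

Finally, $\mathcal F=E(0,0)+s\eta(K-L)+o(\mu)$, which gives assumption 2. Hence $F$ has a critical point.

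**The case $N=4$.** Let $B=\sum m_i^2=K+|a|_2^2$. Replace the parameter $\delta$ by $t\in[\frac14,1]$, defined through

$$\frac\varepsilon4\log\frac K\delta=\eta+\frac\Phi B+\frac\varepsilon4t.$$

Since $\Phi=O(\mu)$, we have $\varepsilon\log(1/\delta)\to4\eta$, so this $\delta$ is admissible. By (5.2) and Proposition 5,

$$KI_0-F=\frac{\varepsilon\delta^2Bt}{4c_4}\big(1+O(K^C\delta)\big).$$

Put $\mathcal F=-\frac{\varepsilon K}8\log(KI_0-F)$. It has the same critical points as $F$. Up to a constant and an error that is exponentially small in $C^1(y,t)$,

$$\mathcal F=\frac KB\Phi+\frac{\varepsilon K}8\big(2t-\log t-\log B\big).$$

For fixed $t$, the right side is $\Phi$ plus a negligible term. Its $t$-derivative is $-\varepsilon K/4$ at $t=\frac14$ and $\varepsilon K/8$ at $t=1$. So Lemma 6 applies, with $[\frac14,1]$ as an extra factor of $X^+$.

If $\mathcal K$ consists of minimizers, then $L=K+\mu$ on $\partial V$. In every dimension we then apply Lemma 6 to $-\mathcal F$, with $X^+$ and $X^-$ exchanged.

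In all cases Proposition 5 gives a weak solution $u=W+\phi$ with $I(u)=KI_0+O(K\Lambda^2)=KI_0+o(1)$. It is classical by standard regularity theory. Since $\|u-Q_i\|_{L^{2^*}(B_i)}\to0$ for $i=1,2$, it changes sign. Rescaling to $\Omega$ preserves the energy and gives the required solution of (1.1). ∎
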